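# SUBANALYTIC CONSTRUCTIBILITY OF RIGID ANALYTIC DIRECT IMAGES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $K$ be an algebraically closed complete non-archimedean field of characteristic zero. We prove that, for an arbitrary morphism $f\colon X\to Y$ of quasi-compact separated rigid analytic varieties over $K$, the functors $R^qf_!$ preserve the étale sheaves, of torsion prime to the residue characteristic, that are locally constant along a finite subanalytic stratification. Huber had proved constructibility when $\dim Y\le 1$. It follows that the Betti numbers of the fibres of an affinoid morphism are bounded and are subanalytic functions on the base. The hypothesis on $K$ is needed: in every positive characteristic we give a family of affinoid curves over the bidisc whose number of connected components is not a subanalytic function.

## 0. INTRODUCTION

This paper proves a constructibility theorem for the étale cohomology of arbitrary families of rigid analytic varieties. For a morphism of algebraic varieties, Chevalley's theorem says that the image is constructible, and the finiteness theorem of SGA 4 says the same of the higher direct images with compact support. The image of an affinoid morphism is in general only subanalytic. We show that in characteristic zero subanalytic sets also suffice to describe how the cohomology of the fibres varies.

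Fix an algebraically closed field $K$, complete for a non-trivial non-archimedean norm, and put $\Lambda=\mathbb Z/N\mathbb Z$ with $N>1$ prime to the residue characteristic. A *variety* is a quasi-compact separated rigid analytic variety over $K$, regarded as an adic space. An étale sheaf of $\Lambda$-modules on a variety $X$ is *subanalytically constructible*, or *sa-constructible*, if its stalks are finite of bounded order and there is a chain of open subanalytic subsets
$$X=V_0\supset V_1\supset\dots\supset V_r=\emptyset$$
such that the sheaf is locally constant on each $V_m\setminus V_{m+1}$. This is modelled on the $\mathbb R$-constructible sheaves of real analytic geometry [**19**]. It includes Huber's constructible sheaves, the Zariski-constructible sheaves and, in characteristic zero, the constant sheaf on any locally closed subanalytic set.

**Theorem.** *Suppose that $K$ has characteristic zero. If $f\colon X\to Y$ is a morphism of varieties and $\mathcal F$ is sa-constructible, then every $R^qf_!\mathcal F$ is sa-constructible. Moreover, the sa-constructible sheaves form the smallest class that contains the finite constant sheaves and is stable under kernels, cokernels, extensions and all the functors $R^qf_!$.*

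*Proof.* See **(6.1)** and **(6.2)**.

**Theorem.** *Suppose that $K$ has characteristic zero, and let $\ell$ be a prime different from the residue characteristic. For a morphism $X\to Y$ of affinoid varieties, the functions*
$$y\mapsto \dim H^q_c(X_y,\mathbb F_\ell)\qquad\text{and}\qquad y\mapsto \dim H^q(X_y,\mathbb F_\ell)$$
*on $Y(K)$ take finitely many values, each of them on a subanalytic set.*

*Proof.* See **(6.3)** and **(6.4)**.

**Theorem.** *If $K$ has positive characteristic, then there is a family of affinoid curves over the closed bidisc for which the set of points with disconnected fibre is not subanalytic.*

*Proof.* See **(A.2)**.

Let us recall what was known. Huber proved constructibility for smooth morphisms [**15**, 6.2.2]. For general morphisms he treated bases of dimension at most one. He did so in characteristic zero in [**16**], and in arbitrary characteristic, generically on the base or for locally algebraic morphisms, in [**17**]. Bhatt and Hansen [**5**] treated proper morphisms and Zariski-constructible sheaves in characteristic zero. In the algebraic setting there are Martin's finiteness theorem for semi-algebraic sets [**23**] and Ito's results on uniformity in $\ell$ [**18**]. To our knowledge, neither constructibility nor a bound on the Betti numbers of the fibres was known for general morphisms with $\dim Y\ge2$.

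The corresponding question for images has a longer history. Schoutens introduced rigid analytic flatificators [**24**] in order to describe images by flattening, a programme he pursued with Gardener in [**11**]. Lipshitz and Robinson [**21**] showed that local blowing ups do not suffice for this, and Cluckers and Lipshitz [**8**] showed that the proposed quantifier elimination fails. What is true is that complements of subanalytic sets are subanalytic [**20**], that quantifiers can be eliminated after adding henselian functions [**8**], and that morphisms can be flattened by blowing ups together with quasi-étale maps (Ducros [**10**]). Sections 2 and 3 give the versions of these results that we need, for all points of the adic space, with short proofs in characteristic zero. We claim little novelty for those two sections.

In Section 4 we show that an sa-constructible sheaf becomes constant after finitely many cuts and étale coverings. This reduces the first theorem to constant coefficients on a relative curve, which is the subject of Section 5. There we blow up flatificators until the branch locus of a finite projection is quasi-finite over the base. We then separate its branches and use Abhyankar's lemma to arrive at a smooth or nodal curve. This last step follows the pattern of Abramovich and de Jong [**1**].

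*0.1. Remark.* The field $K$ has characteristic zero everywhere except in the Appendix. Its residue characteristic is arbitrary. We do not know whether the Betti numbers of the fibres remain bounded in positive characteristic.

**0.2. Notation and Terminology.** Points are points of the adic space, and $X(K)$ is the set of classical points. The words *étale* and *smooth* have the meaning of [**15**], so open immersions are étale. An *étale covering* is a finite, jointly surjective family of étale morphisms of varieties. Dimensions of fibres are measured over classical points. We pass to reduced structures without comment.

We write $\mathbb B$ for the closed unit disc, $\mathbb B^*$ for the punctured disc and $\mathbb B(\varepsilon)$ for the disc of radius $|\varepsilon|$, where $\varepsilon\in K^\times$. For $a\in\mathcal O(Y)$, the symbol $V(a)$ denotes the zero locus of $a$ in $Y$ or in any variety over $Y$.

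A *constructible set* is a Boolean combination of quasi-compact opens. A *constructible sheaf* is one in the sense of [**15**, 2.7.2]: it is locally constant with finite stalks along a finite partition into locally closed constructible sets. For $S$ locally closed, $\mathcal F_S$ is the extension by zero of $\mathcal F|_S$. The letter $M$ denotes a finite $\Lambda$-module, or the constant sheaf with that stalk.

**0.3. Quoted results.** We use the following.

**(F1)** The functor $Rf_!$ has finite cohomological dimension and is compatible with composition and base change. If $f$ is étale, then $f_!$ is exact and its stalks are direct sums over the geometric fibres [**15**, Chapter 5].

**(F2)** If $f$ is a smooth morphism of varieties of relative dimension $d$, then $R^qf_!$ preserves constructible sheaves and vanishes for $q>2d$. The trace map identifies the right adjoint of $Rf_!$ with $f^*(d)[2d]$ [**15**, 6.2.2 and 7.5.3].

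**(F3)** A non-empty constructible set contains a classical point [**14**, §4].

**(F4)** Let $Z_0$ be the zero locus of $z_1,\dots,z_r\in\mathcal O(Z)$, and let $Z(\varepsilon)$ be the tube where all $|z_i|\le|\varepsilon|$. The étale topos of $Z_0$ is the limit of those of the tubes [**15**, 2.4.4]. Hence constructible sets and sheaves on $Z_0$ extend to some tube. So do morphisms over $Z_0$ between given constructible sheaves or étale $Z$-varieties, and any two extensions agree on a smaller tube. In particular, if the $z_i$ belong to a system of étale coordinates, then $Z(\varepsilon)\cong Z_0\times\mathbb B(\varepsilon)^r$ for small $\varepsilon$, and a given constructible set meets a small tube in a product $T_0\times\mathbb B(\varepsilon)^r$.

**(F5)** If the fibres of $Z\to Y$ have dimension at most $n$, then $Z$ is covered by finitely many affinoid opens, each finite over an affinoid that is smooth of relative dimension $n$ over $Y$ [**9**, 4.7 and 4.9].

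**(F6)** The image of a constructible set under a flat morphism of varieties is constructible. This is Raynaud's theorem, obtained by applying Chevalley's theorem to a flat formal model [**6**, 5.2 and 5.11].

**(F7)** Spectra of affinoid algebras admit resolution of singularities and principalization of ideals [**25**].

**(F8)** For each $\delta$ there is an $\varepsilon$ such that every finite étale cover of $\mathbb B^*$ of degree at most $\delta$ splits after restriction to $0<|z|\le|\varepsilon|$ and pull-back by $z\mapsto z^{\delta!}$. This follows from Lütkebohmert's theorem on covers of annuli [**22**, Theorem 2.2], whose constant depends only on the degree. In residue characteristic zero it follows from [**4**, 6.3.5].

## 1. SUBANALYTIC SETS AND DECOMPOSITIONS

**1.1. Definition.** A *piece* is a pair $(Z,S)$, where $Z$ is a variety and $S=(T_1\setminus T_2)\setminus D$, with $T_2\subset T_1$ quasi-compact opens and $D$ a closed analytic subset of $Z$. A subset of a variety $X$ is *subanalytic* if it is a finite union of images of pieces under morphisms $Z\to X$.

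A fibre product surjects onto the fibre product of the underlying sets, so images commute with base change. Hence subanalytic sets are stable under finite unions, finite intersections, images and inverse images.

By (F3), a classical point in the image of a piece is the image of a classical point of that piece. The conditions $|u|\le|v|$ and $|u|<|v|$ can be expressed by introducing a variable $w$ with $u=vw$. On classical points we therefore recover the usual notion, that of an image of a semianalytic set.

**1.2. Definition.** Consider the following three operations on a piece $(Z,S)$.

(D1) For a quasi-compact open $V\subset Z$, replace it by $(Z,S\cap V)$ and $(Z,S\setminus V)$.

(D2) For a closed subvariety $C\subset Z$, replace it by $(C,S\cap C)$ and $(Z,S\setminus C)$.

(D3) Let $g\colon Z'\to Z$ be a morphism of varieties that is étale on a Zariski open set containing $S'=g^{-1}(S)$, with $g(S')=S$. Replace the piece by $(Z',S')$.

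A *decomposition* of $(Z,S)$ is the finite family of pieces $(Z_i,S_i)$ produced by a finite tree of such operations, and its *depth* is the height of the tree. A decomposition of $Z$ means one of $(Z,Z)$. The images of the $S_i$ cover $S$. A decomposition can be refined member by member. It can also be pulled back, with no increase of depth, to any piece that maps into $(Z,S)$.

**1.3. Lemma.** *Let $u\colon Y'\to Y$ be an étale morphism of varieties. There are a decomposition $(Y_m,S_m)$ of $Y$ and $Y$-morphisms $s_{m1},\dots,s_{mm}\colon Y_m\to Y'$ which, at every geometric point of $S_m$, list its preimages in $Y'$ without repetition.*

*Proof.* Let $Y_m$ be the complement of the diagonals in the $m$-fold fibre power of $Y'$ over $Y$. The diagonals are open and closed, so $Y_m$ is a variety étale over $Y$. Its image $V_m$ is a quasi-compact open, which is empty for large $m$. Cut $Y$ into the sets $V_m\setminus V_{m+1}$, cover each of them by $Y_m$, and take for the $s_{mj}$ the projections. ∎

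**1.4. Definition.** Let $\dim Y\le e$. A *generic cover* of $Y$ is a finite family of morphisms $Y_i\to Y$, from smooth connected affinoids of dimension $e$, with the following property. There is a closed analytic subset $Y_0\subset Y$ of dimension less than $e$, containing the image of no $Y_i$, over whose complement the family is étale and surjective onto $Y_{\rm red}$. By (D2) and (D3), the subset $Y_0$ and the complements of its inverse images in the $Y_i$ form a decomposition of $Y$.

Generic covers exist by (F7). If $Y$ is a smooth connected affinoid of dimension $e$, we can choose one that does any of the following:

- makes a given non-zero ideal principal;
- factors through the normalization of $Y$ in a given finite extension of its function field;
- turns finitely many non-zero functions into units times monomials in étale coordinates.

We shall simplify a morphism $f\colon Z\to Y$ by the following *reductions*, pulling back any given subsets of $Z$.

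(R1) Replace $Z$ by the members of an étale covering.

(R2) If $f$ factors through an étale morphism of varieties $Y'\to Y$, replace $Y$ by $Y'$.

(R3) Replace $f$ by its base changes to the members of a generic cover of $Y$.

## 2. FLATIFICATORS

The first two results below are forms of Ducros's theorems on cuttings and on ideals of coefficients [**10**]. Saturating an ideal under relative derivations is a device also used in [**2**].

**2.1. Lemma.** *Let $W\to Y$ be a smooth morphism of varieties of pure relative dimension. Then $W$ has an étale covering by varieties $W_j$ such that $W_j\to Y$ factors through a variety $Y_j$ étale over $Y$, and $W_j\to Y_j$ has a section and connected fibres over classical points.*

*Proof.* By the reduced fibre theorem [**7**, Theorem 2.1], after an étale covering of $Y$ there is a flat formal model $\mathfrak W\to\mathfrak Y$ with geometrically reduced fibres. Let $w$ be a closed point of $\mathfrak W$. The connected component of $w$ in its fibre contains a smooth point. Through this point passes a section over some étale formal neighbourhood $\mathfrak Y_j$ of the image of $w$.

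In $\mathfrak W\times_{\mathfrak Y}\mathfrak Y_j$, the union of those connected components of fibres that meet the section is open [**12**, 15.6.5]. Let $W_j$ be its generic fibre. A fibre of $W_j$ over a classical point has a flat model with reduced and connected special fibre, so it is connected. Finitely many of these opens cover $\mathfrak W$. ∎

**2.2. Proposition.** *Let $W\to Y$ be a smooth morphism of varieties of relative dimension $n$, with a section $\sigma$ and with connected fibres over classical points. Let $\mathcal I$ be a coherent ideal on $W$. Then there is a smallest coherent ideal $\mathfrak f$ on $Y$ such that $\mathcal I\subset\mathfrak f\mathcal O_W$.*

*If, after a base change, $\mathfrak f$ is generated by a non zero-divisor $a$, then $\mathcal I$ becomes $a\mathcal I'$, where the zero locus of $\mathcal I'$ has fibres of dimension less than $n$.*

*Remark.* At a point whose whole fibre lies in the zero locus of $\mathcal I$, the ideal $\mathfrak f$ is the flatificator of $\mathcal O_W/\mathcal I$ in the sense of [**24**, 1.1].

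*Proof.* Let $\mathcal J$ be the smallest ideal that contains $\mathcal I$ and is stable under the derivations of $W$ over $Y$. In relative étale coordinates it is generated by all derivatives of generators of $\mathcal I$. Hence it is coherent and its formation commutes with base change. Let $\mathfrak f$ be the ideal generated by $\sigma^*\mathcal J$. We claim that $\mathcal J=\mathfrak f\mathcal O_W$.

Fix $y\in Y(K)$ and $k\ge1$, and put $A=\mathcal O_{Y,y}/\mathfrak m_y^k$. At a classical point $w$ of the fibre, the complete local ring of $W_A$ is $A[[t_1,\dots,t_n]]$. If $F$ lies in the ideal generated there by $\mathcal J$, then so does
$$F(0)=\sum_\alpha \frac{(-t)^\alpha}{\alpha!}\,\partial^\alpha F .$$
Applying this to the derivatives of $F$ shows that all coefficients of $F$ lie in that ideal. So it equals $\mathfrak b_wA[[t]]$ for a unique ideal $\mathfrak b_w$ of $A$.

For a fixed $\mathfrak b$, the locus where $\mathcal J\mathcal O_{W_A}=\mathfrak b\mathcal O_{W_A}$ is Zariski open. The fibre is smooth and connected, hence irreducible, so $\mathfrak b_w$ does not depend on $w$. Restricting to $\sigma$ gives $\mathfrak b_w=\mathfrak fA$. The claim now follows from Krull's intersection theorem.

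If $\mathcal I\subset\mathfrak a\mathcal O_W$, then $\mathcal J\subset\mathfrak a\mathcal O_W$ and so $\mathfrak f\subset\mathfrak a$. This proves the first assertion.

For the second, $a$ is a non zero-divisor on $W$ and is killed by the relative derivations. So the derivatives of $\mathcal I'$ generate the unit ideal, and $\mathcal I'$ vanishes identically on no fibre. ∎

**2.3. Proposition.** *Let $f\colon Z\to Y$ be a morphism of varieties with $\dim Y\le e$ and with fibres of dimension at most $n$. Let $D\subset Z$ be a closed analytic subset. Finitely many reductions lead to finitely many morphisms of the following form.*

(1) *$Y$ is a smooth connected affinoid of dimension $e$, and $f=p\circ\varphi$. Here $\varphi\colon Z\to W$ is finite, $W$ is a connected affinoid, and $p\colon W\to Y$ is smooth of relative dimension $n$.*

(2) *There are a non-zero $a\in\mathcal O(Y)$ and a closed analytic subset $\Sigma\subset W$, with fibres of dimension less than $n$, such that over $W^\circ=W\setminus(\Sigma\cup V(a))$ the map $Z_{\rm red}\to W$ is étale and $D$ is open and closed in $Z$.*

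*Proof.* By (F5), **(2.1)** and the reductions, we may assume that $Y$ is a smooth connected affinoid of dimension $e$, and that $Z$ is finite over a variety $W$ satisfying the hypotheses of **(2.2)**. Then $W$ is smooth.

As $K$ has characteristic zero, both $Z_{\rm red}$ and $D_{\rm red}$ are étale over $W$ outside a nowhere dense closed analytic subset of $W$. Over the complement of this subset, $D$ is open and closed in $Z$.

Apply **(2.2)** to the ideal of this subset. The resulting ideal $\mathfrak f$ is non-zero, so by (R3) we may assume that it is generated by a non-zero function $a$. Let $\Sigma$ be the zero locus of $\mathcal I'$, and cover $W$ by connected affinoids. ∎

## 3. THE THEOREM OF THE COMPLEMENT

**3.1. Lemma.** (1) *Let $\varphi\colon Z\to W$ be a finite surjective morphism of normal connected affinoids. If $T\subset Z$ is constructible, then so is $\varphi(T)$.*

(2) *Let $p\colon W\to Y$ be a smooth morphism of varieties of relative dimension $n$. Let $E\subset W$ be constructible, and let $\Sigma\subset W$ be closed analytic with fibres of dimension less than $n$. Then $p(E\setminus\Sigma)=p(E)$, and this set is constructible.*

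*Proof.* (1) Replace $Z$ by its normalization in a Galois closure over $W$, and $T$ by its inverse image. The Galois group acts transitively on the fibres of $\varphi$. So $\varphi^{-1}\varphi(T)$ is the union of the conjugates of $T$, which is constructible. Thus $\varphi(T)$ and its complement are both images of constructible sets. Both are therefore closed in the constructible topology, and so they are constructible.

(2) The set $p(E)$ is constructible by (F6). We may assume that $W$ is affinoid with relative étale coordinates $t$. By (F4), for small $\varepsilon$ there is a $Y$-morphism $\tau\colon W\times\mathbb B(\varepsilon)^n\to W$ with
$$\tau(w,0)=w,\qquad t(\tau(w,c))=t(w)+c,\qquad \tau^{-1}(E)=E\times\mathbb B(\varepsilon)^n .$$

Expand the equations of $\tau^{-1}(\Sigma)$ as power series in $c$. Their coefficients have no common classical zero in $W$, because the fibres of $\Sigma$ have dimension less than $n$. So they have no common zero at all. Hence, for every $w\in E$, the Gauss point of the polydisc above $w$ is sent by $\tau$ to a point of $E\setminus\Sigma$ lying over $p(w)$. ∎

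**3.2. Theorem.** *For every subanalytic subset $E$ of a variety $Y$ there is a decomposition of $Y$, each member of which maps either into $E$ or into its complement. In particular, the complement of $E$ is subanalytic.*

*Proof.* Call a set *decomposable* if it admits such a decomposition. Decomposable sets form a Boolean algebra which is stable under inverse images. It contains the constructible sets, and the decomposable subsets of any closed subvariety.

We must show that $E=f(T\setminus D)$ is decomposable, where $f\colon Z\to Y$ is a morphism, $T$ is constructible and $D$ is closed analytic. We use induction on $e=\dim Y$, and then on the maximal dimension $n$ of a fibre of $f$.

The three reductions are permitted. Under (R1), the set $E$ is the union of the new images. Under (R3), use the decomposition in **(1.4)** and the induction hypothesis on $Y_0$. Under (R2), let $E'$ be a decomposable subset of $Y'$ and use **(1.3)**: on $S_m$, the inverse image of $u(E')$ is the union of the decomposable sets $s_{mj}^{-1}(E')$.

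So we may assume that we are in the situation of **(2.3)**. The set $E\cap V(a)$ is decomposable by induction on $e$. The image of $(T\setminus D)\cap\varphi^{-1}(\Sigma)$ is decomposable by induction on $n$. It remains to consider the image of $(T\setminus D)\cap\varphi^{-1}(W^\circ)$.

Let $Z_j$ be the normalizations of those irreducible components of $Z$ that dominate $W$ and do not lie in $D$. Let $E_j\subset W$ be the image of the inverse image of $T$ in $Z_j$. Over $W^\circ$, the set $Z\setminus D$ is the disjoint union of the $Z_j$. So the remaining image is
$$\bigcup_j p(E_j\setminus\Sigma)\setminus V(a),$$
which is decomposable by **(3.1)**. ∎

## 4. SUBANALYTICALLY CONSTRUCTIBLE SHEAVES

**4.1. Definition.** A *stratification* of a variety $X$ is a bounded function $\nu\colon X\to\mathbb N$ such that each set $\{\nu\ge m\}$ is open and subanalytic. Its *strata* are the level sets of $\nu$, which are subanalytic by **(3.2)**. A sheaf is *sa-constructible* if its stalks are finite of bounded order and it is locally constant on the strata of some stratification.

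The sum of two stratifications is a stratification, and both summands are locally constant on its strata. Hence sa-constructible sheaves are stable under kernels, cokernels, extensions and tensor products. They are also stable under inverse images, and under direct images by closed immersions. Constructible sheaves are sa-constructible, and so is $M_S$ for any piece $(Z,S)$.

**4.2. Lemma.** *Let $\mathcal F$ be a sheaf on $Z$, and let the pieces $(Z_i,S_i)$, with morphisms $g_i\colon Z_i\to Z$, form a decomposition of $(Z,S)$. If all $(g_i^*\mathcal F)_{S_i}$ are sa-constructible, then so is $\mathcal F_S$.*

*Proof.* It is enough to treat a single operation. For (D1) and (D2), the sheaf $\mathcal F_S$ is an extension of the two given sheaves.

For (D3), let $\nu'$ be a stratification adapted to $(g^*\mathcal F)_{S'}$. Write $S=V_1\setminus V_2$ with $V_2\subset V_1$ open and subanalytic. For $x\in S$ put
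$$\nu(x)=1+\max\{\nu'(x'):g(x')=x\}.$$
Put $\nu=0$ outside $V_1$, and give $\nu$ a constant value larger than all the others on $V_2$. As $g$ is open near $S'$, this is a stratification.

Let $x\in S$, and let $x'$ attain the maximum, say $m$. Then $\{\nu'\ge m\}$ contains an étale neighbourhood of $x$. The part of it that lies over the stratum of $x$ is contained in $\{\nu'=m\}$. So $\mathcal F_S$ is locally constant on that stratum. ∎

**4.3. Corollary.** (1) *If $S\subset X$ is locally closed and subanalytic, and $\mathcal F$ is sa-constructible, then so is $\mathcal F_S$.*

(2) *If $u\colon Y'\to Y$ is an étale morphism of varieties, then $u_!$ preserves sa-constructible sheaves.*

*Proof.* The sheaf $\Lambda_S$ is sa-constructible by **(3.2)** and **(4.2)**, which gives (1). For (2), in the notation of **(1.3)**, the pull-back of $u_!\mathcal G$ to $S_m$ is $\bigoplus_j s_{mj}^*\mathcal G$. Now apply **(4.2)**. ∎

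**4.4. Lemma.** *Let $V$ be a rigid analytic space, and let $p\colon V\times\mathbb B^*\to V$ be the projection, with unit section $\sigma$. Let $\mathcal F$ be a sheaf on $V\times\mathbb B^*$ that is constructible on every affinoid open and constant on every fibre over a classical point. Then $\mathcal F\cong p^*\sigma^*\mathcal F$.*

*Proof.* We show that there is a unique isomorphism restricting to the identity along $\sigma$. Uniqueness allows us to glue, so we may assume that $V$ is affinoid and replace $\mathbb B^*$ by a closed annulus containing $1$.

By (F2), the truncation map $Rp_!\mathcal F\to R^2p_!\mathcal F[-2]$ is adjoint to a morphism of constructible sheaves
$$\mathcal F\to p^*R^2p_!\mathcal F(1).$$
Its formation commutes with base change, since that of the trace does. On a classical fibre, where $\mathcal F$ is constant, it is inverse to the trace isomorphism of a connected curve. So the supports of its kernel and cokernel are constructible sets without classical points, and by (F3) they are empty. Thus $\mathcal F$ is a pull-back, which gives existence.

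The difference of two isomorphisms as required vanishes along $\sigma$, hence on all classical fibres. By (F3) again, it is zero. ∎

**4.5. Theorem.** *A sheaf on a variety $X$ is sa-constructible if and only if it is constant, with finite stalk, on each member of some decomposition of $X$. In particular, the set of points where the stalk of an sa-constructible sheaf has a given isomorphism type is subanalytic.*

*Proof.* The condition is sufficient by **(4.2)**. Conversely, apply **(3.2)** to the strata. We are left with a piece $(Z,S)$ and a sheaf $\mathcal F=\mathcal F_S$ that is locally constant on $S$. Let $\delta$ bound the orders of the automorphism groups of its stalks.

We use induction on $d=\dim Z$, which disposes of closed analytic subsets of smaller dimension. By **(1.4)** we may then assume that $Z$ has étale coordinates $z_1,\dots,z_d$ and that
$$S=T\cap\{z_1\cdots z_r\ne0\},$$
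with $T$ locally closed and constructible. We now use induction on $r$.

If $r=0$, then $S$ is quasi-compact. So $\mathcal F$ becomes constant on finitely many affinoid étale neighbourhoods whose images cover $S$.

Let $r>0$. The variety $Z$ is covered by the tube $Z(\varepsilon)$ of (F4) and the opens $|z_i|\ge|\varepsilon|$, for $i\le r$. On the latter, $r$ drops. For small $\varepsilon$ we may therefore assume, after rescaling, that
$$Z=Z_0\times\mathbb B^r,\qquad S=T_0\times(\mathbb B^*)^r .$$

Consider the punctured discs that are parallel to a coordinate axis and pass through a classical point of $S$. On each of them, $\mathcal F$ is trivialized by a finite étale cover of degree at most $\delta$. Shrink $\varepsilon$ by the factor given in (F8), and raise $z_1,\dots,z_r$ to the power $\delta!$, which is an operation (D3). Now $\mathcal F$ is constant on all these punctured discs.

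Applying **(4.4)** once for each variable, we find that $\mathcal F|_S$ is the pull-back of a locally constant sheaf on $T_0$. The case $r=0$ finishes the proof. ∎

## 5. RELATIVE CURVES

**5.1. Observation.** *Let $g\colon Z'\to Z$ be as in (D3), let $g_k$ be its $k$-fold fibre power, and let $\mathcal F=\mathcal F_S$. For any morphism $f\colon Z\to Y$, if all the sheaves $R^q(fg_k)_!\,g_k^*\mathcal F$ with $k\ge1$ are sa-constructible, then so are all the $R^qf_!\mathcal F$.*

Indeed, the Čech complex
$$\cdots\to g_{2!}g_2^*\mathcal F\to g_{1!}g_1^*\mathcal F\to\mathcal F\to0$$
is exact, as one sees on stalks. Since $Rf_!$ has finite cohomological dimension, only finitely many terms of the associated spectral sequence contribute to each degree.

For $b\in\mathcal O(Y)$, let $N_b$ be the closed subspace $xy=b$ of $Y\times\mathbb A^2$.

**5.2. Lemma.** *Let $f\colon Z\to Y$ be a morphism of varieties that is smooth, or that factors through an étale morphism $Z\to N_b$. Then the sheaves $R^qf_!M$ are sa-constructible.*

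*Proof.* The smooth case is (F2). In the other case, after rescaling $x$, $y$ and $b$, the image of $Z$ lies in the part $N'$ of $N_b$ where $|x|,|y|\le1$. By **(4.3)** we may assume that $|b|\le1$ on $Y$. Let $p\colon N'\to Y$ be the projection. By (F2), it is enough to show that $R^qp_!\mathcal H$ is sa-constructible for every constructible sheaf $\mathcal H$ on $N'$.

The locus $x=y=0$ maps isomorphically onto $V(b)\subset Y$. Two applications of (F4) give a constructible sheaf $\mathcal G$ on $Y$ and an isomorphism $\mathcal H\cong p^*\mathcal G$ on a tube $|x|,|y|\le|\varepsilon|$. The opens $|x|\ge|\varepsilon|$ and $|y|\ge|\varepsilon|$ are smooth over $Y$. By Mayer–Vietoris and (F2), we may replace $N'$ by the tube. After rescaling again, we may thus assume that $\mathcal H=p^*\mathcal G$.

Over $V(b)$, the space $N'$ is a union of two relative discs meeting along a section. Over $Y\setminus V(b)$, the coordinate $x$ identifies $N'$ with the complement of $\{|x|<|b|\}$ in the relative unit disc. The coordinate $t=x/b$ identifies $\{|x|<|b|\}$ with the complement of $\{|t|=1\}$ in another relative unit disc.

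So on each of these two parts of $Y$, the complex $Rp_!p^*\mathcal G$ is obtained by finitely many cones from restrictions of complexes $Rp'_!p'^*\mathcal G$, where $p'$ is the projection from $Y\times\mathbb B$, from $Y\times\{|t|=1\}$ or from $Y$. These have constructible cohomology by (F2), and **(4.2)** concludes the proof. ∎

**5.3. Theorem.** *Let $f\colon Z\to Y$ be a morphism of varieties, and let $U\subset Z$ be a Zariski open subset whose fibres have dimension at most one. Then the sheaves $R^qf_!M_U$ are sa-constructible.*

*Proof.* Call $(Z,U)$ *good* if the conclusion holds for every $M$ and for the pull-back of $U$ to every variety étale over $Z$. Call $Z$ good if $(Z,Z)$ is good. We prove that $(Z,U)$ is always good, by induction on $e=\dim Y$, and then on the maximal dimension $n$ of a fibre of $Z$.

*Step 0: formal rules.* The three reductions are permitted. For (R1) this follows from **(5.1)**, because the fibre powers of a covering are étale over its members. For (R2) it follows from **(4.3)**. For (R3) it follows from base change, **(4.2)** and the induction hypothesis on $Y_0$. We have two more rules.

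(E) Let $C\subset Z$ be a closed analytic subset with $(C,U\cap C)$ good. Then $(Z,U)$ is good if and only if $(Z,U\setminus C)$ is good. This is the excision sequence. By induction, it allows us to disregard whatever lies over a closed analytic subset of $Y$ of dimension less than $e$.

(G) Let $Z_1\to Z$ be a morphism such that the inverse image $U_1$ of $U$ is a torsor over $U$ under a finite group, possibly trivial. If $(Z_1,U_1)$ is good, then so is $(Z,U)$. This follows from **(5.1)**, since the fibre powers of $U_1$ are disjoint unions of copies of $U_1$.

*Step 1: the cases $n\ne1$.* If $n\le1$, then by (E) it is enough to treat $U=Z$.

Let $n=0$. By **(2.3)** and (R2), we may assume that $Z$ is finite over a smooth connected affinoid $Y$. Pass to a generic cover that splits the generic fibre. There is then a morphism to $Z$, from a disjoint union of copies of $Y$, which is an isomorphism over a dense Zariski open subset of $Y$. So $Z$ is good by (E), (G) and **(5.2)**.

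Let $n\ge2$, and apply **(2.3)** with $D=Z\setminus U$. The part of $U$ over $W^\circ$ is smooth of relative dimension $n$ over $Y$, so it is empty. Thus $U\subset\varphi^{-1}(\Sigma)\cup V(a)$, and we conclude by (E) and the two induction hypotheses.

From now on $n=1$ and $U=Z$. We shall consider two types of morphism. In both, $Y$ is a smooth connected affinoid of dimension $e$, the function $a\in\mathcal O(Y)$ is non-zero, and $Z$ is finite over a variety $W$.

$(\mathrm A_m)$ $W$ is étale over $Y\times\mathbb A^1$, with coordinate $t$. The map $Z\to W$ is étale outside $V(a)$ and $m$ sections $t=s_i$, where $s_i\in\mathcal O(Y)$.

$(\mathrm N)$ $W$ is étale over $N_b$, where $b$ divides $a$. The map $Z\to W$ is étale outside $V(a)$.

We may always multiply $a$ by a non-zero function.

*Step 2: reduction to $(\mathrm A_m)$.* Start from **(2.3)**. By (R1) we may assume that $W$ has a relative étale coordinate $t$. The fibres of $\Sigma$ are finite. So by (F5), $\Sigma$ is covered by affinoid opens $\Sigma_j$ that are finite over affinoids $Y_j$ étale over $Y$.

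Each $\Sigma_j$ embeds as an open subset of $\Sigma\times_YY_j$. Choose a quasi-compact open $W_j\subset W\times_YY_j$ whose intersection with $\Sigma\times_YY_j$ is $\Sigma_j$. The $W_j$, together with a suitable quasi-compact open disjoint from $\Sigma$, form an étale covering of $W$.

By (R1) and (R2) we may therefore assume that $\Sigma$ is finite over $Y$. Then $t|_\Sigma$ is a root of a monic polynomial over $\mathcal O(Y)$. By (R3) we may assume that this polynomial splits, and we have reached type $(\mathrm A_m)$.

*Step 3: for $m\ge2$, type $(\mathrm A_m)$ reduces to types $(\mathrm A_{m-1})$ and $(\mathrm N)$.* We may assume that the $s_i$ are distinct and that $s_1=0$. By (R3), applied to the ideal $(s_2,\dots,s_m)$, we may assume after renumbering that $b=s_2$ divides all the others. Write $s_i=bs_i'$ and replace $a$ by $ab$.

Blow up the ideal $(t,b)$ on $Y\times\mathbb A^1$, and pull this blowing up back to $W$ and $Z$. It is proper and is an isomorphism outside $V(a)$, so by (E) and (G) we may replace $Z$ by its pull-back. The blowing up has two charts:

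- $Y\times\mathbb A^1$, with coordinate $t'=t/b$;
- $N_b$, with coordinates $x=t$ and $y=b/t$.

Outside $V(a)$, the $i$-th section is given by $t'=s_i'$ in the first chart and by $s_i'y=1$ in the second.

Since $s_1'=0$ and $s_2'=1$, every point of the first chart has a neighbourhood that misses one of the sections. The remaining points lie in the second chart and satisfy $y=0$, so they have a neighbourhood that misses all the sections. Now apply (R1).

*Step 4: monomial form.* We are left with types $(\mathrm A_1)$, with $s_1=0$, and $(\mathrm N)$. By (R3) we may assume that $Y$ has étale coordinates $a_1,\dots,a_e$ and that $V(a)=V(a_1\cdots a_e)$. In type $(\mathrm N)$ we may also assume that $b$ is a monomial in the $a_i$, after absorbing a unit into $y$.

If $b=b_1b_2$, blow up the ideal $(x,b_1)$ on $N_b$. This is an isomorphism outside $V(a)$. Its charts are $N_{b_2}$, with coordinates $x/b_1$ and $y$, and $N_{b_1}$, with coordinates $x$ and $b_1/x$.

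Using (E), (G), (R1) and induction on the degree of $b$, we reduce to $b=a_1$ or $b=1$. The latter case is of type $(\mathrm A_1)$, since $N_1$ is open in $Y\times\mathbb A^1$.

*Step 5: Abhyankar's lemma.* We may assume that $W$ is affinoid. In the two remaining cases it has the étale coordinates
$$(t,a_1,\dots,a_e)\qquad\text{and}\qquad(x,y,a_2,\dots,a_e)$$
respectively. The map $Z\to W$ is étale over the open set $W^\circ$ where no coordinate vanishes.

Let $W_k$ and $Y_k$ be obtained from $W$ and $Y$ by adjoining $k$-th roots of all their coordinates. Then $W_k$ is étale over $Y_k\times\mathbb A^1$ in the first case. In the second case it is étale over the node
$$x^{1/k}y^{1/k}=a_1^{1/k}$$
above $Y_k$.

Let $\tilde Z$ be the normalization of $W_k$ in the pull-back of $Z|_{W^\circ}$. Apply Abhyankar's lemma [**13**, XIII 5.2] to the regular $\mathbb Q$-scheme $\operatorname{Spec}\mathcal O(W)$. It shows that $\tilde Z$ is étale over $W_k$ for suitable $k$. By **(5.2)**, $\tilde Z$ is good over $Y_k$.

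Over $W^\circ$, the natural morphism $\tilde Z\to Z\times_YY_k$ is a $\mu_k$-torsor. In both varieties, the part that is not over $W^\circ$ is the union of $V(a)$ and, in the first case, the locus $t=0$. This locus has finite fibres over $Y_k$, so it is good by Step 1. By (E) and (G), the variety $Z\times_YY_k$ is good over $Y_k$. By (R3), $Z$ is good over $Y$. ∎

## 6. THE CONSTRUCTIBILITY THEOREM

**6.1. Theorem.** *Let $f\colon X\to Y$ be a morphism of varieties, and let $\mathcal F$ be an sa-constructible sheaf on $X$. Then every $R^qf_!\mathcal F$ is sa-constructible.*

*Proof.* By Mayer–Vietoris we may assume that $X$ is affinoid. Then $f$ factors as a closed immersion $X\to Y\times\mathbb B^d$ followed by the projection. By the Leray spectral sequence, it is enough to treat the projection $Y\times\mathbb B\to Y$. In view of **(4.5)**, this is a special case of the following claim.

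*Let $(Z,S)$ be a piece, and let $f\colon Z\to Y$ be a morphism such that $S$ lies in a Zariski open set $U$ with fibres of dimension at most one. Let $\mathcal F$ be constant with finite stalk on each member of a decomposition of $(Z,S)$. Then the sheaves $R^qf_!\mathcal F_S$ are sa-constructible.*

We use induction on the depth of the decomposition. In depth zero, $\mathcal F_S=M_S$ with $S=(T_1\setminus T_2)\setminus D$, and we may enlarge $D$ so that it contains $Z\setminus U$. Apply **(5.3)** to $T_1$ and $T_2$, and use the exact sequence
$$0\to M_{T_2\setminus D}\to M_{T_1\setminus D}\to M_S\to0 .$$

If the first operation is (D1) or (D2), use the excision sequence.

Suppose that it is (D3), given by $g\colon Z'\to Z$. Each fibre power of $(Z',S')$ over $Z$ maps to $(Z',S')$, so it has a decomposition of smaller depth on which $\mathcal F$ is constant. It also lies in a Zariski open set that is étale over $U$, and this set has fibres of dimension at most one. So the induction hypothesis applies to every fibre power, and **(5.1)** proves the claim. ∎

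**6.2. Corollary.** *Let $\mathcal C$ be a class of sheaves on varieties that contains the finite constant sheaves and is stable under kernels, cokernels, extensions and all functors $R^qf_!$. Then $\mathcal C$ contains every sa-constructible sheaf.*

*Proof.* Using open and closed immersions, kernels and cokernels, we see that $\mathcal C$ contains $M_S$ for every piece $(Z,S)$. Now use **(4.5)** and induction on the depth. The operations (D1) and (D2) give extensions. For (D3), the Čech complex in **(5.1)** presents $\mathcal F_S$ as a cokernel. ∎

**6.3. Corollary.** *In the situation of **(6.1)**, the modules $H^q_c(X_y,\mathcal F)$, for $y\in Y(K)$, are finite and fall into finitely many isomorphism classes. Each class occurs on a subanalytic set. This applies in particular to $\mathcal F=\Lambda_S$, for any locally closed subanalytic $S\subset X$.*

*Proof.* Combine **(6.1)** with base change, **(4.5)** and **(4.3)**. ∎

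**6.4. Corollary.** *Let $X\to Y$ be a morphism of affinoid varieties, and let $\Lambda=\mathbb F_\ell$. Then the function $y\mapsto\dim H^q(X_y,\Lambda)$ on $Y(K)$ is bounded and has subanalytic level sets.*

*Proof.* Write $X$ as the zero locus of $F_1,\dots,F_r$ in $Y\times\mathbb B^d$. Let $X_y(\varepsilon)\subset\mathbb B^d$ be the tube where all $|F_j(y,\cdot)|\le|\varepsilon|$. For non-zero $\varepsilon,\eta\in\mathbb B(K)$, let $\rho(y,\varepsilon,\eta)$ be the rank of the restriction map
$$H^q(X_y(\varepsilon),\Lambda)\to H^q(X_y(\varepsilon\eta),\Lambda).$$
The tubes are smooth of dimension $d$. By Poincaré duality, $\rho$ is also the rank of
$$H_c^{2d-q}(X_y(\varepsilon\eta),\Lambda)\to H_c^{2d-q}(X_y(\varepsilon),\Lambda).$$

As $(y,\varepsilon,\eta)$ varies, these tubes form two open subanalytic subsets of $Y\times\mathbb B^2\times\mathbb B^d$, one contained in the other. By **(6.1)**, the last map is thus a stalk of a morphism of sa-constructible sheaves on $Y\times\mathbb B^2$. Applying **(4.5)** to the image of this morphism, we see that $\rho$ is bounded and has subanalytic level sets.

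By (F4), $H^q(X_y,\Lambda)$ is the direct limit of the $H^q(X_y(\varepsilon),\Lambda)$. Hence its dimension is
$$\lim_{\varepsilon\to0}\ \lim_{\eta\to0}\ \rho(y,\varepsilon,\eta).$$
The level sets of this function are obtained from those of $\rho$ by Boolean operations and projections. They are subanalytic by **(3.2)**. ∎

*Remark.* Theorem **(6.1)** does not hold with $Rf_*$ in place of $Rf_!$. By **(3.2)**, a subanalytic set is determined by its classical points. For the inclusion $j\colon\mathbb B\to\mathbb P^1$, the support of $j_*\Lambda$ is the union of $\mathbb B$ and one point of rank two, so it is not subanalytic.

## APPENDIX: A COUNTEREXAMPLE IN POSITIVE CHARACTERISTIC

**A.1. Definition.** Let $K$ now have characteristic $p>0$. Definition **(1.1)** still makes sense, and (F3) and the first part of (F4) remain valid. Choose $\pi\in K$ with $0<|\pi|<1$. For $k\ge1$, put $\gamma_k=\pi^k$ if $k$ is a square and $\gamma_k=0$ otherwise. Let $X\subset\mathbb B^4$ be given, in coordinates $(a,b,t,\zeta)$, by
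$$\zeta^p-a^{p-1}\zeta=a^{p-1}bt+\sum_{k\ge1}\gamma_kt^{p^k}.$$
Let $f=(a,b)\colon X\to\mathbb B^2$.

For $a\neq0$, the fibre is an Artin–Schreier cover of the $t$-disc. So it is smooth and has either $1$ or $p$ connected components. Let $E$ be the set of classical points with $a\ne0$ whose fibre is disconnected.

**A.2. Theorem.** *The set $E$ is not subanalytic. Consequently, neither the number of connected components of the fibres of $f$ nor the rank of the stalks of $R^2f_!\Lambda$ is a subanalytic function on $\mathbb B^2(K)$.*

*Proof.* With $z=\zeta/a$, the equation of a fibre becomes
$$z^p-z=(b/a)\,t+a^{-p}\sum_{k\ge1}\gamma_kt^{p^k}.$$
Its unique solution in $tK[[t]]$ is $\sum_{k\ge0}z_kt^{p^k}$, where
$$z_0=-b/a,\qquad z_k=z_{k-1}^p-\gamma_ka^{-p}.\tag{1}$$
The fibre is disconnected exactly when the cover has a section, that is, when $z_k\to0$. In that case $|\zeta|\le1$ along the section, and so
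$$|az_k|\le1\quad\text{on }E,\text{ for all }k.\tag{2}$$

Every non-zero $a\in\mathbb B(K)$ is the first coordinate of a point of $E$. Indeed, choose $k_0$ such that $|\gamma_ka^{-p}|<1$ for $k>k_0$. Put $z_{k_0}=0$ and solve (1) backwards. This gives $|z_0|\le|a|^{-1}$, so that $b=-az_0$ lies in $\mathbb B(K)$, and then $z_k\to0$.

Suppose that $E$ is subanalytic. Then there is a piece $(Z,T\setminus D)$ over $\mathbb B^2$, with $T$ constructible, whose classical points map into $E$ and on which $|a|$ takes arbitrarily small values. Passing to affinoid opens, irreducible components and normalizations, we may assume that $Z$ is a normal connected affinoid and that $D$ is nowhere dense.

The constructible topology is compact, so $T$ meets $V(a)$. By (F3) it does so in a classical point, and by (F4) it contains a connected affinoid neighbourhood $\Omega$ of that point. By (2), the functions $az_k$ are bounded on $\Omega\setminus D$. By the Riemann extension theorem [**3**], they belong to $\mathcal O(\Omega)$.

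The function $a$ is a non-zero non-unit of the normal domain $\mathcal O(\Omega)$. Let $v$ be the $\mathbb Z$-valued valuation of a height one prime containing it. Then $v(a)>0$, and
$$v(z_k)\ge-v(a)\quad\text{for all }k.\tag{3}$$

Choose $J$ with $p^J>v(a)$. Choose a square $k>J$ such that there is no other square within distance $J$ of $k$. By (1),
$$z_{k+J}=z_k^{p^J}\qquad\text{and}\qquad z_{k-1}=z_{k-1-J}^{p^J}.$$
Since $v$ takes integer values, (3) forces $v(z_k)\ge0$ and $v(z_{k-1})\ge0$. But then $\gamma_ka^{-p}=z_{k-1}^p-z_k$ has non-negative valuation. This is absurd, because $\gamma_k\in K^\times$ and $v(a)>0$.

For the last assertion, note that $H^2_c$ of a smooth curve is free over $\Lambda$, of rank equal to the number of connected components. ∎

## REFERENCES

1. D. Abramovich and A. J. de Jong, *Smoothness, semistability, and toroidal geometry*, J. Algebraic Geom. 6 (1997).
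2. D. Abramovich, M. Temkin and J. Włodarczyk, *Relative desingularization and principalization of ideals*, arXiv:2003.03659.
3. W. Bartenwerfer, *Der erste Riemannsche Hebbarkeitssatz im nichtarchimedischen Fall*, J. Reine Angew. Math. 286/287 (1976).
4. V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
5. B. Bhatt and D. Hansen, *The six functors for Zariski-constructible sheaves in rigid geometry*, Compositio Math. 158 (2022).
6. S. Bosch and W. Lütkebohmert, *Formal and rigid geometry II. Flattening techniques*, Math. Ann. 296 (1993).
7. S. Bosch, W. Lütkebohmert and M. Raynaud, *Formal and rigid geometry IV. The reduced fibre theorem*, Invent. Math. 119 (1995).
8. R. Cluckers and L. Lipshitz, *Strictly convergent analytic structures*, J. Eur. Math. Soc. 19 (2017).
9. A. Ducros, *Variation de la dimension relative en géométrie analytique p-adique*, Compositio Math. 143 (2007).
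10. A. Ducros, *Dévisser, découper, éclater et aplatir les espaces de Berkovich*, Compositio Math. 157 (2021).
11. T. S. Gardener and H. Schoutens, *Flattening and subanalytic sets in rigid analytic geometry*, Proc. London Math. Soc. 83 (2001).
12. A. Grothendieck, *Éléments de géométrie algébrique IV, troisième partie*, Publ. Math. IHÉS 28 (1966).
13. A. Grothendieck, *Revêtements étales et groupe fondamental (SGA 1)*, Lecture Notes in Math. 224, Springer, 1971.
14. R. Huber, *Continuous valuations*, Math. Z. 212 (1993).
15. R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.
16. R. Huber, *A finiteness result for the compactly supported cohomology of rigid analytic varieties*, J. Algebraic Geom. 7 (1998).
17. R. Huber, *A finiteness result for the compactly supported cohomology of rigid analytic varieties, II*, Ann. Inst. Fourier 57 (2007).
18. K. Ito, *Uniform local constancy of étale cohomology of rigid analytic varieties*, J. Inst. Math. Jussieu 23 (2024).
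19. M. Kashiwara and P. Schapira, *Sheaves on manifolds*, Springer, 1990.
20. L. Lipshitz and Z. Robinson, *Model completeness and subanalytic sets*, Astérisque 264 (2000).
21. L. Lipshitz and Z. Robinson, *Flattening and analytic continuation of affinoid morphisms: remarks on a paper of Gardener and Schoutens*, Proc. London Math. Soc. 91 (2005).
22. W. Lütkebohmert, *Riemann's existence problem for a p-adic field*, Invent. Math. 111 (1993).
23. F. Martin, *Cohomology of locally closed semi-algebraic subsets*, Manuscripta Math. 144 (2014).
24. H. Schoutens, *Rigid analytic flatificators*, Quart. J. Math. 50 (1999).
25. M. Temkin, *Functorial desingularization over Q: boundaries and the embedded case*, Israel J. Math. 224 (2018).
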